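# The two-phase problem for elliptic measure without a modulus of continuity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bishop's two-phase problem asks whether mutual absolute continuity of the harmonic measures of two disjoint domains in $\mathbb R^{n+1}$ forces rectifiability. We solve it for two classes of operators whose coefficients satisfy no Hölder or Dini-type condition. The coefficients are assumed to be in VMO if $n\ge2$, and merely measurable if $n=1$.

1. For every such operator in nondivergence form, the common part of the Riesz measures of two nonnegative subsolutions with $u_1u_2=0$ is carried by countably many bi-Lipschitz discs.
2. For every such operator in divergence form that has bi-Lipschitz harmonic coordinates, the common part of the elliptic measures of two arbitrary disjoint domains is $n$-rectifiable and absolutely continuous with respect to $\mathcal H^n$.

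The second class contains all matrices of Dini mean oscillation, which answers a question of Merlo, Mourgoglou and Puliatti. The proofs use no singular integrals and no monotonicity formula.

**Contents.** 1. Introduction. 2. Preliminaries and notation. 3. A square function estimate. 4. A bi-Lipschitz parametrization. 5. Absolute continuity. 6. Applications to free boundary problems.

## 1. Introduction

### 1.1. History and state of the art

A subset of $\mathbb R^{n+1}$ is *$n$-rectifiable* if countably many Lipschitz images of $\mathbb R^n$ cover it up to an $\mathcal H^n$-null set. Bishop proved the following theorem in the plane [Bi91] and conjectured it in higher dimensions [Bi92]. After the work of Kenig, Preiss and Toro [KPT09], it was established by Azzam, Mourgoglou, Tolsa and Volberg [AMT17, AMTV19].

**Theorem A.** *Let $\omega_1,\omega_2$ be the harmonic measures of two disjoint domains $\Omega_1,\Omega_2\subset\mathbb R^{n+1}$, and let $E\subset\partial\Omega_1\cap\partial\Omega_2$. If $\omega_1|_E\ll\omega_2|_E\ll\omega_1|_E$, then there is an $n$-rectifiable set $F\subset E$ with $\omega_1(E\setminus F)=0$ on which $\omega_1$, $\omega_2$ and $\mathcal H^n$ are mutually absolutely continuous.*

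The proof combines blow-ups, the Alt–Caffarelli–Friedman formula, and a rectifiability criterion for the Riesz transform [GiT18]. See [To26] for a survey.

Now let $L_A=-\operatorname{div}(A\nabla\,\cdot\,)$, where $A$ is real, bounded and uniformly elliptic. Let $\mathtt w_A(r)$ be the supremum of the $L^1$ mean oscillation of $A$ over balls of radius $r$. Thus $A\in\mathrm{VMO}$ when $\mathtt w_A(r)\to0$ as $r\to0$.

For VMO coefficients, Azzam and Mourgoglou [AM19] showed that the set of mutual absolute continuity has flat tangent measures and dimension $n$. Goering and Skorobogatova [GS25] obtained similar conclusions for pairs of operators in NTA domains. Rectifiability was proved by Puliatti [Pu22] for Hölder coefficients. The strongest result of this kind that we know is [MMP25, Theorem 1.5].

**Theorem B.** *Let $n\ge2$. Assume that $\mathtt w_A$ satisfies a double Dini condition at small scales, an integrability condition at large scales, and*
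$$\limsup_{r\to0}r^{-\gamma}\,\mathtt w_A(r)<\infty\quad\text{for some }\gamma>0.\tag{1.1}$$
*Then Theorem A holds for the elliptic measures of $L_A$, for Wiener regular domains and compact $E$.*

By Campanato's theorem, (1.1) still forces $A$ to be Hölder continuous. The authors of [MMP25] ask whether it can be removed.

### 1.2. Motivation and setting

Continuity of $A$ does not suffice for Theorem A. A quasiconformal map with continuous dilatation can bend a circle into an unrectifiable curve, as we recall in Section 6.3. This suggests that some rate of continuity is essential.

We show that a rate is needed only to control one change of variables. If linear functions are solutions, then no rate is needed at all. Linear functions solve every equation in nondivergence form, and they solve an equation in divergence form once it is written in harmonic coordinates.

**Nondivergence form.** Let
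$$L=\sum_{i,j}a_{ij}\partial_{ij},\qquad a \text{ symmetric, measurable and uniformly elliptic},\quad a\in\mathrm{VMO}\text{ if }n\ge2.\tag{1.2}$$
Fix a ball $\mathbb B$. Let $W=G(x_0,\cdot)$, where $G$ is the Green function of $L$ in $10\mathbb B$ and $x_0\in9\mathbb B\setminus8\mathbb B$. Then $W$ is a positive solution of the adjoint equation near $\overline{\mathbb B}$. Put $dm=W\,dx$.

We call $u$ a *subsolution with Riesz measure $\mu$* in an open set $U\subset\mathbb B$ if there are $u_j\in W^{2,n+1}_{\rm loc}(U)$ such that
$$Lu_j\ge0,\qquad u_j\to u\ \text{ in }L^1_{\rm loc}(U,m),\qquad (Lu_j)\,m\rightharpoonup\mu .$$
Locally, this class contains all continuous $L$-subharmonic functions. It also contains the Green function $G_\Omega(\cdot,x)$ of any domain, extended by zero, away from the pole (Remark 2.2). For the Laplacian, the Riesz measure of a Green function is harmonic measure. In general it is the harmonic measure of the normalized adjoint equation of [Ba84], which differs from the exit distribution of $L$.

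**Divergence form.** We say that $L_A$ has *bi-Lipschitz harmonic coordinates* in an open set $U$ if there is a bi-Lipschitz map $\Phi\colon U\to\mathbb R^{n+1}$ whose components satisfy $\operatorname{div}(A^T\nabla\Phi_j)=0$. We do not assume that $A$ is symmetric.

### 1.3. Main results I: operators in nondivergence form

We write $\mu_1\wedge\mu_2$ for the largest measure below both $\mu_1$ and $\mu_2$.

**Theorem 1.1.** *Let $n\ge1$ and let $L$ satisfy (1.2). Let $u_1,u_2\ge0$ be subsolutions in $U$ with Riesz measures $\mu_1,\mu_2$, and assume that $u_1u_2=0$ a.e. Then, for every $\varepsilon>0$, the measure $\mu_1\wedge\mu_2$ vanishes outside a countable union of $(1+\varepsilon)$-bi-Lipschitz images of $n$-dimensional discs.*

So the theorem holds for all continuous coefficients in every dimension, and for all measurable coefficients in the plane.

The starting point is that the averages of $d\mu_1/d(\mu_1+\mu_2)$ form a bounded martingale. Consequently, at almost every point and at each scale, a combination $u_1-\tau u_2$ is close to a solution, and the errors are square summable over the scales. The interior $C^{1,\gamma}$ estimate turns this into square summable approximation by affine functions. That estimate holds under (1.2), and the oscillation of the coefficients never appears as an error term. A flow of level sets then produces the discs.

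### 1.4. Main results II: elliptic measure

**Theorem 1.2.** *Let $n\ge1$ and let $A$ be real, bounded and uniformly elliptic, with $A\in\mathrm{VMO}$ if $n\ge2$. Let $\omega_i$ be the elliptic measure of $L_A$ in $\Omega_i$ with pole $x_i$, where $\Omega_1,\Omega_2\subset\mathbb R^{n+1}$ are disjoint domains. Let $E\subset\partial\Omega_1\cap\partial\Omega_2$ be a Borel set, and assume that $L_A$ has bi-Lipschitz harmonic coordinates near each point of $E$.*

*If $\omega_1|_E\ll\omega_2|_E\ll\omega_1|_E$, then there is an $n$-rectifiable set $F\subset E$ with $\omega_1(E\setminus F)=0$ on which $\omega_1$, $\omega_2$ and $\mathcal H^n$ are mutually absolutely continuous.*

**Corollary 1.3.** *Let $A$ be real, bounded and uniformly elliptic. Theorem A holds for the elliptic measures of $L_A$ in each of the following cases:*

1. *$\int_0^1\mathtt w_A(r)\,\frac{dr}r<\infty$;*
2. *$A\in\mathrm{VMO}$, and $\sum_j\partial_jA_{ij}\in L^q_{\rm loc}$ for all $i$ and some $q>n+1$;*
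3. *$n=1$, and $\sum_j\partial_jA_{ij}=0$ for all $i$.*

Case 1 answers the question of [MMP25]. It also removes the double Dini condition, the large-scale condition and Wiener regularity. In cases 2 and 3 the modulus of continuity is unrestricted. For example, $A$ may be $\operatorname{diag}(A_1,\dots,A_{n+1})$ with each $A_i$ continuous and independent of $x_i$, or the cofactor matrix of the Hessian of a uniformly convex $C^2$ function. Theorem 1.2 also covers every Riemannian metric that is continuous in harmonic coordinates. For the Laplacian it gives a new proof of Theorem A.

In Theorem B, absolute continuity with respect to $\mathcal H^n$ comes from a monotonicity formula that needs a Dini modulus. We use instead that the fluxes of the coordinate functions through the discs are bounded, and so generate a second martingale.

Several ingredients adapt known ideas.

- Lemma 2.4 is close to martingale estimates for $\alpha$-numbers [To09, Or19]. For the relation between such numbers and rectifiability, see [ATT20].
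- The iteration in Section 3 is of Campanato–Caffarelli type [Ca89]. For the two-phase problem with a Hölder ratio $d\omega_1/d\omega_2$, see [En16].
- Proposition 4.1 is a continuous version of the constructions of Toro and David–Toro [Tor95, DT12].
- Lemma 5.2 is a local form of a criterion of Fefferman, Kenig and Pipher [FKP91].
- The use of harmonic coordinates to gain regularity goes back at least to [DeK81].

We do not treat the one-phase problem or the quantitative problems of [MMP25]. Theorem 1.1 makes no claim of absolute continuity, and we do not know whether it holds for measurable coefficients when $n\ge2$.

### 1.5. Outline of the paper

Section 2 lists the properties shared by our two classes of operators and proves the martingale estimate. Section 3 contains the main square function estimate. In Section 4 we construct the discs, and in Section 5 we prove absolute continuity. Section 6 completes the proofs and shows that the hypothesis on harmonic coordinates cannot be dropped.

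## 2. Preliminaries and notation

### 2.1. General notation

We write $f_\pm=\max(\pm f,0)$, $\chi_S$ for the indicator of $S$, and $[f]_{\gamma,B}$ for the Hölder seminorm on $B$. A *dyadic number* is an integer power of $2$. The constants $C$ and $c$, and those in $\lesssim$ and $\approx$, depend only on $n$, the ellipticity and the VMO modulus, unless a subscript says otherwise. All balls are small, and their tenfold dilates lie in the open set under consideration. The radius of $B$ is denoted by $r$, and
$$\|f\|_B=\frac1{m(B)}\int_B|f|\,dm .$$

### 2.2. Two classes of operators

We treat two cases together.

**Case N.** The operator is (1.2), and $m$ and the subsolutions are as in Section 1.2. Solutions are strong solutions in $W^{2,n+1}_{\rm loc}$.

**Case D.** The operator is $\operatorname{div}(\mathcal A\nabla\,\cdot\,)$, where $\mathcal A$ is bounded and uniformly elliptic, its columns are divergence free, and $\mathcal A\in\mathrm{VMO}$ if $n\ge2$. Here $m$ is Lebesgue measure and solutions are weak solutions. A subsolution with Riesz measure $\mu$ is a function $u\in W^{1,2}_{\rm loc}$ with $\operatorname{div}(\mathcal A\nabla u)=\mu\ge0$. For smooth $v$ we have $\operatorname{div}(\mathcal A\nabla v)=\sum a_{ij}\partial_{ij}v$, where $a$ is the symmetric part of $\mathcal A$.

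Let $g_B(x,y)$ be the Green function of $2B$, divided by $W(y)$ in Case N. Put
$$G_B\nu(x)=\int_Bg_B(x,y)\,d\nu(y),\qquad G_B^*\psi(y)=\int_Bg_B(x,y)\psi(x)\,dm(x).$$

**Lemma 2.1.** *In both cases there is $\gamma\in(0,1)$ such that the following hold.*

**(H1)** *The measure $m$ is doubling and has the same null sets as Lebesgue measure.*

**(H2)** *Affine functions are solutions. Nonnegative solutions satisfy Harnack's inequality. Solutions obey the comparison principle with smooth functions $b$ such that $\sum a_{ij}\partial_{ij}b\ge0$. Every solution $v$ in $B$ satisfies*
$$\sup_{\frac12B}\big(|v|+r|\nabla v|\big)+r^{1+\gamma}[\nabla v]_{\gamma,\frac12B}\le C\|v\|_B .$$

**(H3)** *$G_B\nu$ is a solution in every open subset of $B$ where $\nu$ vanishes. If $|\psi|\le1$, then*
$$\sup_B|G_B^*\psi|+r^\gamma[G_B^*\psi]_{\gamma,B}\le Cr^2 .$$

**(H4)** *If $u$ is a subsolution with Riesz measure $\mu$, then $u+G_B\mu$ agrees a.e. with a solution in $B$, and $r^2\mu(B)\le C\int_{4B}|u|\,dm$.*

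*Proof. Case N.* The Dirichlet problem in balls is uniquely solvable in $W^{2,n+1}$, and the estimate in (H2) holds with $\sup_B|v|$ on the right. See [CFL93] for VMO coefficients, and [Ta66] and [GT01, Theorem 12.4] for $n=1$. Harnack's inequality, the comparison principle and the local maximum principle with arbitrary exponent are in [GT01, Chapter 9].

By [FS84], $W$ is an $A_\infty$ weight, which gives (H1). The local maximum principle with a small exponent and Hölder's inequality then give $\sup_{\frac12B}u\le C\|u\|_B$ for strong subsolutions. This completes (H2).

We use the following kernel estimates [Ba84, FGMS88, Es00]. The function $g_B(\cdot,y)$ is a solution away from $y$. For $x,y,y'\in B$ with $2|y-y'|\le|x-y|$,
$$g_B(x,y)\approx\int_{|x-y|}^{4r}\frac{s\,ds}{m(B(y,s))},\qquad |g_B(x,y)-g_B(x,y')|\le C\Big(\frac{|y-y'|}{|x-y|}\Big)^{\gamma_0}g_B(x,y).$$
For smooth coefficients, the constants and $\gamma_0>0$ depend only on $n$ and the ellipticity. The estimates extend to (1.2) by mollification and uniqueness.

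By reverse doubling, the first estimate gives $\int_{B\cap B(y,\delta)}g_B(x,y)\,dm(x)\lesssim r^2(\delta/r)^{\gamma_1}$ for some $\gamma_1>0$. Summing the second estimate over dyadic annuli gives (H3) for any $\gamma<\min(\gamma_0,\gamma_1)$.

Let $u_j$ approximate $u$, and put $\mu_j=(Lu_j)\,m$. The solution in $2B$ with boundary values $u_j$ is at most $C\|u_j\|_{4B}$. Hence $G_B\mu_j\le C\|u_j\|_{4B}+|u_j|$ in $B$. Since $G_B^*1\gtrsim r^2$ on $B$, integrating over $B$ and letting $j\to\infty$ gives the inequality in (H4).

For a cutoff $\eta\in C_c(B)$, the function $u_j+G_B(\eta\mu_j)$ is a solution in the interior of $\{\eta=1\}$. By (H3) it converges weakly in $L^1(B,m)$ to $u+G_B(\eta\mu)$, and by (H2) the limit is a solution there. The rest of (H4) follows.

*Case D.* Mollifying $\mathcal A$ keeps its columns divergence free. So weak solutions are limits of classical solutions of nondivergence equations satisfying (1.2) uniformly, which gives the estimate in (H2). The remaining assertions follow from the De Giorgi–Nash–Moser theory and Caccioppoli's inequality [GT01, Chapter 8]. For the inequality in (H4), apply these to $u+t$ truncated from below, or note that we only use it for $u\ge0$, where it is immediate. ∎

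In Case D we need one more estimate. If $\nu\in W^{-1,2}$ is a signed measure with compact support in $B$, then
$$\int_B|\nabla G_B\nu|\le Cr\,\sup\Big\{\Big|\int\phi\,d\nu\Big|:\ \sup_B|\phi|+r^\gamma[\phi]_{\gamma,B}\le1\Big\}.\tag{2.1}$$
To see this, test $\nabla G_B\nu$ against a bounded vector field. The solution in $W_0^{1,2}(2B)$ of the adjoint equation with the divergence of that field as datum is Hölder continuous [GT01, Theorems 8.16 and 8.24]. We decrease $\gamma$ if necessary.

**Remark 2.2.** In Case N, let $u$ be continuous and $L$-subharmonic on a closed ball. Solve $Lu_j=j(u_j-u)$ with boundary values $u$. The maximum principle gives $u_j\ge u$, so $Lu_j\ge0$, and it also gives $u_j\to u$ uniformly. The mass bound proved above provides a weak limit of the measures $(Lu_j)\,m$ along a subsequence. For the same reason, $L^1(m)$ limits of subsolutions are subsolutions. Green functions of arbitrary domains are such limits, by exhaustion with smooth domains.

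### 2.3. Affine functions

Since $m$ is doubling, every affine function $\ell$ satisfies
$$\|\ell\|_{B(x,r)}\approx\sup_{B(x,r)}|\ell|\approx|\ell(x)|+r|\nabla\ell|.\tag{2.2}$$

**Lemma 2.3.** *There is $\delta_0>0$ with the following properties. Let $\ell$ be affine and vanish at a point of $\frac12B$, and let $P=r|\nabla\ell|>0$.*

*(a) If $\ell'$ is affine and $\|\ell_+-\ell'_+\|_B\le\delta P$ with $\delta\le\delta_0$, then $\sup_B|\ell-\ell'|\le C\delta P$.*

*(b) Every solution $v$ in $B$ satisfies $\|\ell_+-v\|_B\ge cP$.*

*(c) If $u\ge0$ is a subsolution with Riesz measure $\mu$ and $\|u-\ell_+\|_B\le\delta_0P$, then $r^2\mu(B)\ge cP\,m(B)$.*

*Proof.* (a) There is a ball $B'\subset B$ of radius $r/8$ on which $\ell\ge P/8$. If $\ell'\le0$ somewhere in $\frac12B'$, then $\ell'\le0$ on a ball of radius $r/32$ inside $B'$. This is impossible for small $\delta_0$. So $\ell_+-\ell'_+=\ell-\ell'$ on $\frac12B'$, and (2.2) applies.

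(b) Normalize $r=P=1$, and let $z\in\frac12B$ be a zero of $\ell$. By (2.2), applied to a ball on each side of $\{\ell=0\}$, every affine $\ell'$ satisfies $\|\ell_+-\ell'\|_{B(z,\rho)}\ge c\rho$. We may assume $\|\ell_+-v\|_B\le1$. Then (H2) shows that $v$ is within $C\rho^{1+\gamma}$ of an affine function on $B(z,\rho)$. Fix $\rho$ small and use doubling.

(c) Apply (b) to $v=u+G_B\mu$. By (H3), $\|G_B\mu\|_B\le Cr^2\mu(B)/m(B)$. ∎

### 2.4. A martingale estimate

**Lemma 2.4.** *There is a dyadic number $K=K(n)\ge1$ with the following property. Let $\sigma$ be a finite Borel measure and let $h\in L^\infty(\sigma)$. Then there are Borel functions $h_k$ and $\alpha_k\ge0$ such that, for $\sigma$-a.e. $x$, we have $h_k(x)\to h(x)$, $\sum_{k\ge0}\alpha_k(x)^2<\infty$, and*
$$\Big|\int\varphi\,(h-h_k(x))\,d\sigma\Big|\le\alpha_k(x)\,\sigma(B(x,2^{-k}K))$$
*for all $\varphi$ supported in $B(x,2^{-k})$ with $[\varphi]_\gamma\le2^{k\gamma}$.*

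*Proof.* Fix a dyadic lattice. Let $h_R$ be the $\sigma$-average of $h$ on a cube $R$, let $l(R)$ be the side length, and let $\Delta_Qh$ be the martingale differences. For $\sigma(R)>0$ put
$$\alpha(R)=\frac1{\sigma(R)}\sum_{Q\subset R}\Big(\frac{l(Q)}{l(R)}\Big)^\gamma\|\Delta_Qh\|_{L^1(\sigma)}.$$
We have $(h-h_R)\chi_R=\sum_{Q\subset R}\Delta_Qh$, and each $\Delta_Qh$ has mean zero. Hence
$$\Big|\int_R\varphi\,(h-h_R)\,d\sigma\Big|\lesssim[\varphi]_\gamma\,l(R)^\gamma\,\alpha(R)\,\sigma(R).$$
By the Cauchy–Schwarz inequality,
$$\alpha(R)^2\sigma(R)\lesssim\sum_{Q\subset R}\Big(\frac{l(Q)}{l(R)}\Big)^\gamma\|\Delta_Qh\|_{L^2(\sigma)}^2 .$$
Summing over $R$ gives $\sum_R\alpha(R)^2\sigma(R)\lesssim\|h\|^2_{L^2(\sigma)}$. So $\sum_{R\ni x}\alpha(R)^2<\infty$ for $\sigma$-a.e. $x$.

By the one-third trick, there are finitely many lattices such that every ball $B(x,2^{-k})$ lies in a cube $R\subset B(x,2^{-k}K)$ from one of them. Take the first such cube in a fixed enumeration, and set $h_k(x)=h_R$ and $\alpha_k(x)=C\alpha(R)$. ∎

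## 3. A square function estimate

In Sections 3–5, $u_1,u_2\ge0$ are subsolutions, in Case N or Case D, with $u_1u_2=0$ a.e. Their Riesz measures are $\mu_1$ and $\mu_2$. Put $\sigma=\mu_1+\mu_2$ and $\Omega=\{u_1>0\}$. All statements are local, so we may assume that $\sigma$ is finite.

For $p\ne0$, $\ell(y)=p\cdot(y-x)$ and $B=B(x,r)$, define
$$e(x,r;p)=\frac{\|u_1-\ell_+\|_B}{r|p|}\qquad\text{in Case N},$$
$$e(x,r;p)=\frac{\|u_1-\ell_+\|_B}{r|p|}+\frac{\|\nabla u_1-p\chi_\Omega\|_B}{|p|}+\|\chi_\Omega-\chi_{\{\ell>0\}}\|_B\qquad\text{in Case D}.$$
Let $e(x,r)=r+\inf_pe(x,r;p)$. Choose $p_{x,r}$ with $e(x,r;p_{x,r})\le e(x,r)$, and write $\ell_{x,r}(y)=p_{x,r}\cdot(y-x)$. The function $e$ is upper semicontinuous, and by doubling
$$e(x,r)^2\le C\int_r^{2r}e(x,t)^2\,\frac{dt}t.\tag{3.1}$$

**Theorem 3.1.** *For $(\mu_1\wedge\mu_2)$-a.e. $x$ there is $r_x>0$ such that $\int_0^{r_x}e(x,r)^2\,\frac{dr}r<\infty$.*

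We may multiply $u_2$ by any power of $2$. It is therefore enough to consider the set
$$E=\Big\{x:\ \lim_{r\to0}\frac{\mu_1(B(x,r))}{\mu_2(B(x,r))}\text{ exists and lies in }\big(\tfrac12,2\big)\Big\}.$$
When $x$ is fixed we write $B_r=B(x,r)$, $\|f\|_r=\|f\|_{B_r}$ and $N(r)=\|u_1+u_2\|_r$. We will often use that, for $\tau>0$,
$$u_1=(u_1-\tau u_2)_+,\qquad \tau u_2=(u_1-\tau u_2)_-.\tag{3.2}$$

### 3.1. Approximation by solutions

Let $\kappa=1/(8K)$.

**Lemma 3.2.** *For $\sigma$-a.e. $x\in E$ and all small dyadic $r$, there are $\tau(r)\in[\frac12,2]$, a number $\alpha(r)=\alpha(x,r)$, and a solution $v$ in $B_{\kappa r}$ such that*
$$\|u_1-\tau(r)u_2-v\|_{\kappa r}\le\alpha(r)N(r),\qquad \sum_{r\ \rm dyadic}\alpha(r)^2<\infty .$$
*In Case D we also have $r\|\nabla(u_1-\tau(r)u_2-v)\|_{\kappa r}\le\alpha(r)N(r)$.*

*Proof.* Apply Lemma 2.4 to $h=d\mu_1/d\sigma$, which lies in $(\frac13,\frac23)$ a.e. on $E$. Let $\rho=2^{-k}=r/(4K)$ and $\tau(r)=h_k(x)/(1-h_k(x))$. Then
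$$\nu:=\mu_1-\tau(r)\mu_2=\frac{(h-h_k(x))\,\sigma}{1-h_k(x)} .$$
Let $\eta$ be a standard cutoff with compact support in $B_\rho$ and $\eta=1$ on $B_{\rho/2}=B_{\kappa r}$. Put $w=G_{B_\rho}(\eta\nu)$. By (H3) and (H4), $v=u_1-\tau(r)u_2+w$ is a solution in $B_{\kappa r}$. Moreover, by (H3), Lemma 2.4 and (H4),
$$\int_{B_\rho}|w|\,dm=\sup_{|\psi|\le1}\int\eta\,G_{B_\rho}^*\psi\,d\nu\lesssim\rho^2\alpha_k(x)\,\sigma(B_{r/4})\lesssim\alpha_k(x)\,m(B_r)\,N(r).$$
In Case D, the gradient bound follows in the same way from (2.1). Take $\alpha(r)=C\alpha_k(x)$. ∎

The next lemma takes the place of any thickness assumption on the domains.

**Lemma 3.3.** *For $\sigma$-a.e. $x\in E$ there are arbitrarily small dyadic $r$ such that $\|u_i\|_{\kappa r/16}\ge cN(r)$ for $i=1,2$.*

*Proof.* For $\sigma$-a.e. $x$ we have $\liminf_{r\to0}r^{-n-1}\sigma(B_r)>0$. So there are arbitrarily small dyadic $r$ with $\sigma(B_{2r})\le C\sigma(B_{\kappa r/64})$. Fix one, and put $M=r^2\sigma(B_{2r})/m(B_r)$. Since $x\in E$, (H4) gives $\|u_i\|_{\kappa r/16}\ge cM$. It remains to show that $N(r)\le CM$.

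Let $P_i=G_{B_{2r}}\mu_i$, so that $\|P_i\|_r\le CM$. The function $u_i+P_i$ is a nonnegative solution in $B_{2r}$. On $B_r$ it is comparable to its infimum $H_i$ over $B_r$.

At a.e. point one of $u_1,u_2$ vanishes, so $\min(H_1,H_2)\le P_1+P_2$ a.e. in $B_r$. Hence $\min(H_1,H_2)\le CM$. On $\{u_1>0\}\cap B_r$ we have $P_2\ge H_2$, and therefore
$$cMH_2\le\|u_1P_2\|_r\le CH_1M .$$
By symmetry $H_1\approx H_2$. Thus $N(r)\lesssim H_1+H_2\lesssim M$. ∎

### 3.2. Decay of the excess

For $\tau\in[\frac12,2]$ and affine $\ell$, define the *excess*
$$\mathcal E(r;\tau,\ell)=\frac{\|u_1-\tau u_2-\ell\|_r}{N(r)} .$$
If it is at most $\frac14$, then $\|\ell\|_r\approx N(r)$.

**Lemma 3.4.** *There are a dyadic $\theta\le\kappa/4$ and constants $\varepsilon_0>0$, $C_1\ge1$ with the following property. Let $x$ and $r$ be as in Lemma 3.2, and suppose that $\delta:=\mathcal E(r;\tau,\ell)+\alpha(r)\le\varepsilon_0$. Put $\tau'=\tau(r)$. Then $N(\theta r)\approx N(r)$, and there are an affine function $\ell'$ and $t\in[\frac14,4]$ such that*
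$$\mathcal E(\theta r;\tau',\ell')\le\tfrac12\,\mathcal E(r;\tau,\ell)+C_1\alpha(r),\qquad \|\ell'-t\ell\|_r\le C_1\delta N(r).$$
*In Case D we also have $r\|\nabla(u_1-\tau'u_2-\ell')\|_{\theta r}\le C_1\delta N(r)$.*

*Proof.* Normalize $N(r)=1$, and let $v$ be given by Lemma 3.2. Put $\zeta=1-\tau'/\tau$. By (3.2), $u_1-\tau'u_2$ is within $C\delta$ of $\ell_+-(\tau'/\tau)\ell_-=\ell+\zeta\ell_-$ in the norm $\|\cdot\|_r$. Hence
$$\|\ell+\zeta\ell_--v\|_{\kappa r}\le C\delta .$$
Suppose that $\ell$ vanishes somewhere in $B_{\kappa r/2}$. Since $v-\ell$ is a solution, Lemma 2.3(b) applied to $-\ell$ gives $|\zeta|\,r|\nabla\ell|\le C\delta$, and we take $t=1$. Otherwise $\ell+\zeta\ell_-=t\ell$ on $B_{\kappa r/2}$, with $t=1$ or $t=\tau'/\tau$. In both cases
$$\|v-t\ell\|_{\kappa r/2}\le C\delta .$$

Let $\ell'$ be the first-order Taylor polynomial of $v$ at $x$. Apply (H2) to $v-t\ell$. We get $\|\ell'-t\ell\|_r\le C\delta$ and
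$$|v-\ell'|\le C\theta^{1+\gamma}\delta,\qquad r|\nabla(v-\ell')|\le C\delta\qquad\text{on }B_{\theta r},$$
where $C$ does not depend on $\theta$. Therefore
$$\|u_1-\tau'u_2-\ell'\|_{\theta r}\le C\theta^{1+\gamma}\delta+C_\theta\,\alpha(r).$$
The gradient bound in Case D follows likewise.

By (2.2), $N(\theta r)\ge\frac12\|\ell\|_{\theta r}-C_\theta\delta\ge c\theta$, provided $\varepsilon_0$ is small in terms of $\theta$. Here $c$ does not depend on $\theta$. Fix $\theta$ so that $C\theta^\gamma/c\le\frac12$, and then fix $\varepsilon_0$. ∎

### 3.3. A first flat scale

Let $E_j$ be the set of $x\in E$ at which Lemma 3.2 applies for all dyadic $r\le2^{-j}$, with $\alpha(x,r)\le\varepsilon_0/(4C_1)$. These sets exhaust $E$ up to a null set.

**Lemma 3.5.** *For $\sigma$-a.e. $x\in E_j$ there are a dyadic $r\le2^{-j}$, a number $\tau\in[\frac12,2]$ and an affine $\ell$ with $\mathcal E(r;\tau,\ell)<\varepsilon_0/2$.*

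*Proof.* The set $S$ of exceptional points is relatively closed in $E_j$. Suppose that $\sigma(S)>0$. Let $x\in S$ be a $\sigma$-density point of $S$ that satisfies Lemma 3.3. Take a small radius $r$ from that lemma, and let $\tau$, $\alpha$, $v$ be given by Lemma 3.2. Note that $\alpha\to0$ as $r\to0$. Rescale so that $r=1$ and $N(1)=m(B_1)=1$.

By (3.2) and Lemma 3.3, there are points $y_\pm\in B_{\kappa/16}$ with $\pm v(y_\pm)\ge c$. By (H2), $v$ is bounded in $C^{1,\gamma}(B_{\kappa/2})$. So $v\ge c/2$ on a ball of definite radius around $y_+$.

Let $z\in B_{\kappa/4}$ be a zero of $v$ nearest to $y_+$. On an annulus centered at $y_+$, compare $v$ with Hopf's barrier
$$c'\big(|y-y_+|^{-M}-|z-y_+|^{-M}\big),$$
where $M$ is large in terms of $n$ and the ellipticity. This gives $|\nabla v(z)|\ge c$.

Put $\ell(y)=\nabla v(z)\cdot(y-z)$. For dyadic $\rho<\kappa/8$,
$$\|u_1-\tau u_2-\ell\|_{B(z,2\rho)}\le C\rho^{1+\gamma}+C_\rho\,\alpha .$$
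Fix $\rho$ small, and then take the original radius so small that $\alpha$ is negligible. Every point of $B(z,\rho)$ then has excess less than $\varepsilon_0/2$ at radius $\rho$. Hence $B(z,\rho)\cap S=\varnothing$.

On the other hand, Lemma 2.3(c) gives $\sigma(B(z,\rho))\ge c_\rho$, and (H4) gives $\sigma(B_{1/4})\le C$. Since $B(z,\rho)\subset B_{1/4}$, this contradicts the fact that $x$ is a density point of $S$. ∎

### 3.4. The proof of Theorem 3.1

Let $x\in E_j$ satisfy Lemmas 3.3 and 3.5. Starting from the radius $r_0$ given by Lemma 3.5, we can iterate Lemma 3.4 indefinitely. We obtain radii $r_k=\theta^kr_0$ and pairs $(\tau_k,\ell_k)$ whose excesses satisfy
$$\mathcal E_{k+1}\le\tfrac12\mathcal E_k+C_1\alpha(r_k).$$
Hence the sequence $\delta_k=\mathcal E_k+\alpha(r_k)$ is square summable.

Next we show that the zero set of $\ell_k$ passes near $x$. Let
$$q_k=\frac{|\ell_k(x)|}{|\ell_k(x)|+r_k|\nabla\ell_k|}\in[0,1].$$
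Lemma 3.4 and (2.2) give
$$q_{k+1}=\frac{q_k}{q_k+\theta(1-q_k)}+O(\delta_k).$$
The map $q\mapsto q/(q+\theta(1-q))$ fixes $0$ and $1$ and moves every other point of $[0,1]$ to the right. Since $\delta_k\to0$, either $q_k\to0$ or $q_k\to1$.

If $q_k\to1$, then $\ell_k$ has constant sign on $B_{r_k}$ for large $k$. By (3.2), $\min_i\|u_i\|_r=o(N(r))$ as $r\to0$, which contradicts Lemma 3.3. So $q_k\to0$. For large $k$ we then have $q_k\le\frac12q_{k+1}+C\delta_k$. Thus $q_k\lesssim\sum_{i\ge0}2^{-i}\delta_{k+i}$, and $(q_k)$ is square summable.

Fix a large $k$. Put $p=\nabla\ell_k$, $\ell(y)=p\cdot(y-x)$, $u=u_1-\tau_ku_2$ and $w=(u-\ell)/|p|$. Since $N(r_k)\approx r_k|p|$, we have
$$\|w\|_{r_k}\lesssim(\delta_k+q_k)\,r_k .$$
By (3.2), this bounds the first term of $e(x,r_k;p)$.

In Case D we also have $\|\nabla w\|_{r_k}\lesssim\delta_{k-1}$. This bounds the second term, because $\nabla u_1=\chi_\Omega\nabla u$. For the third term, consider the cylinder centered at $x$ with axis $p$, radius $r_k/2$ and height $r_k$. On a.e. segment $I$ of this cylinder parallel to $p$, the set $\Omega\,\triangle\,\{\ell>0\}$ is contained in $\{|\ell|\le|p|\sup_I|w|\}$. Its length is therefore at most
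$$2\sup_I|w|\le2\int_I\big(r_k^{-1}|w|+|\nabla w|\big).$$
Integrating over the segments bounds the third term on $B_{r_k/2}$.

In both cases, $e(x,r)\lesssim r+\delta_{k-1}+\delta_k+q_k$ for $r_{k+1}/2<r\le r_k/2$. The theorem follows. ∎

## 4. A bi-Lipschitz parametrization

Let $\varepsilon>0$ be small. By Theorem 3.1 and inner regularity, $\mu_1\wedge\mu_2$ is carried by countably many compact sets $F$ that satisfy, after a translation and a dilation,
$$0\in F\subset B(0,1),\qquad \int_0^{10^8}e(x,r)^2\,\frac{dr}r\le\varepsilon^2\quad\text{for all }x\in F.\tag{4.1}$$
Here $e$ and $\ell_{x,r}$ are transported by the same change of variables. By (3.1), $e(x,r)\le C\varepsilon$ for $x\in F$ and $r\le10^7$.

**Proposition 4.1.** *Assume (4.1) with $\varepsilon$ small enough. There are a closed disc $\mathbb D\subset\mathbb R^n$, a $(1+C\varepsilon)$-bi-Lipschitz map $\Psi$ from $\mathbb D$ onto a set $\Gamma\subset\mathbb R^{n+1}$, and a smooth function $V_0$ on $B(0,10)\setminus F$, with the following properties.*

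*(a) $\Gamma\cap B(0,10)=F\cup\{V_0=0\}$, and $\Psi^{-1}(F)$ lies in the interior of $\mathbb D$.*

*(b) If $x\in F$, $r\le1$ and $z\in\Gamma\cap B(x,r)$, then $|\ell_{x,r}(z)|\le C\varepsilon r|p_{x,r}|$.*

*(c) If $x\in F$, $\rho\le1$, $y\in B(x,5\rho)$ and $\rho\le\operatorname{dist}(y,F)\le2\rho$, then, with $r=10^4\rho$,*
$$|V_0(y)-\ell_{x,r}(y)|\le C\,e(x,r)\,\rho\,|p_{x,r}| .$$

*Proof.* **A defining function.** Let $s(y,t)$ be the distance from $(y,t)\in\mathbb R^{n+1}\times\mathbb R$ to $F\times\{0\}$. Take a Whitney decomposition of the complement of $F\times\{0\}$ into cubes $Q_j$ of diameter $s_j$. Take the usual partition of unity $\vartheta_j$, so that $s_j/2\le s\le6s_j$ on $\operatorname{supp}\vartheta_j$. We keep only the indices for which this support meets $\{s<100\}$. Let $z_j$ be the projection of the center of $Q_j$ to $\mathbb R^{n+1}$, and let $B_j=B(z_j,100s_j)$.

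Suppose that $(y,t)\in\operatorname{supp}\vartheta_j$, and that $s=s(y,t)$, $x$ and $r$ satisfy
$$0<s<100,\qquad x\in F,\qquad |x-y|\le5s,\qquad 10^3s\le r\le10^5s.\tag{4.2}$$
Then $x\in\frac12B_j$, $B_j\subset B(x,r)$ and $r\approx s_j$. Hence
$$\|u_1-(\ell_{x,r})_+\|_{B_j}\lesssim e(x,r)\,s\,|p_{x,r}| .$$
Let $\ell_j$ minimize $\|u_1-\ell_+\|_{B_j}$ over all affine $\ell$. A minimizer exists because minimizing sequences are bounded, by Lemma 2.3(a). The same lemma gives
$$\sup_{B_j}|\ell_j-\ell_{x,r}|\lesssim e(x,r)\,s\,|p_{x,r}|$$
for every $x$ and $r$ as in (4.2).

Define $V(y,t)=\sum_j\vartheta_j(y,t)\,\ell_j(y)$ and $V_0=V(\cdot,0)$. Whenever (4.2) holds,
$$s^{-1}|V-\ell_{x,r}|+|\nabla_yV-p_{x,r}|+|\partial_tV|+s|\nabla^2_yV|\le C\,e(x,r)\,|p_{x,r}|.\tag{4.3}$$
This proves (c).

**The flow.** By (4.3), the vector field
$$X=-\,\partial_tV\,\frac{\nabla_yV}{|\nabla_yV|^2}$$
is smooth on $\{0<s<100\}$ and satisfies $|X|\le C\varepsilon$. The function $V$ is constant along the trajectories of $\dot y=X(y,t)$.

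Apply (4.3) on $B(0,30)\times\{10\}$, with $x=0$ and $r=10^5$. Consider the cylinder centered at $0$ with axis $p_{0,r}$, radius $20$ and height $40$. Inside it, the zero set of $V(\cdot,10)$ is a graph over a disc $\mathbb D$, with height and Lipschitz constant at most $C\varepsilon$. Flow this graph from $t=10$ down to $t=0$. Each trajectory has a limit as $t\to0$, and this defines $\Psi$.

**The bi-Lipschitz estimate.** Let $y_1,y_2$ be two of these trajectories. Put $\Delta(t)=|y_1(t)-y_2(t)|$ and $s(t)=s(y_1(t),t)$. Let $x\in F$ be nearest to $y_1(0)$, and put $\rho=|x-y_1(0)|$. Since $|X|\le C\varepsilon$,
$$\tfrac12(t+\rho)\le s(t)\le2(t+\rho),\qquad |y_1(t)-x|\le t+\rho .$$

Suppose that $\Delta(t)\le s(t)/2$. Then (4.2) holds along the segment from $y_1(t)$ to $y_2(t)$, with this $x$ and with $r=10^4(t+\rho)$. Write $e=e(x,r)$. Since $V(\cdot,t)$ vanishes at both endpoints, Taylor's formula and (4.3) give
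$$|\nabla_yV(y_i,t)\cdot(y_1-y_2)|\lesssim e\,|p_{x,r}|\,\frac{\Delta^2}{s(t)},\qquad i=1,2 .$$
At both endpoints $X$ is parallel to $\nabla_yV$ and $|X|\lesssim e$. Hence
$$\Big|\frac{d}{dt}\log\Delta\Big|\lesssim\frac{e(x,10^4(t+\rho))^2}{t+\rho}.\tag{4.4}$$

Let $t_1$ be the supremum of the times at which $\Delta>s/2$, with $t_1=0$ if there are none. By (4.4) and (4.1), $\log\Delta$ varies by at most $C\varepsilon^2$ on $[t_1,10]$. Also $\Delta(t_1)\ge t_1/2$, so
$$|\Delta(0)-\Delta(t_1)|\le C\varepsilon t_1\le C\varepsilon\Delta(t_1).$$
Thus $\Delta(0)/\Delta(10)=1+O(\varepsilon)$, and $\Psi$ is $(1+C\varepsilon)$-bi-Lipschitz.

**Properties (a) and (b).** By continuity, $V_0=0$ on $\Gamma\cap B(0,10)\setminus F$. Conversely, flowing a zero of $V_0$ forward in $t$ shows that it lies in $\Gamma$.

Let $x\in F$ and let $t>0$ be small. By (4.3), $V(\cdot,t)$ changes sign on the segment with endpoints $x\pm\frac t2\,p/|p|$, where $p=p_{x,10^4t}$. The trajectory through the resulting zero shows that $\operatorname{dist}(x,\Gamma)\le t$. Since $\Gamma$ is compact, $x\in\Gamma$. The map $\Psi$ moves points by at most $C\varepsilon$, so $\Psi^{-1}(F)$ lies in the interior of $\mathbb D$. This proves (a).

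For (b), let $y(t)$ be the trajectory with $y(0)=z$. Then $V(y(r),r)=0$ and $|y(r)-z|\le C\varepsilon r$. So (4.3) gives $|\ell_{x,10^4r}(z)|\le C\varepsilon r|p_{x,10^4r}|$. By Lemma 2.3(a), we may replace the radius $10^4r$ by $r$. ∎

## 5. Absolute continuity

**Theorem 5.1.** *In Case D, $\mu_1\wedge\mu_2\ll\mathcal H^n$.*

### 5.1. A dyadic criterion

Let $\lambda\ne0$ be a Radon measure on $\mathbb R^d$, and let $f$ be a bounded vector-valued function. Fix $c_0\in(0,1)$ and $C_0>0$. For a dyadic cube $R$, put $\Theta_R=\lambda(R)/|R|$, and let $f_R$ be the Lebesgue average of $f$ on $R$. Let $\eta_R\ge0$ be the least number such that
$$\Big|\frac{\Theta_{R'}}{\Theta_R}-1\Big|\le\eta_R+C_0|f_{R'}-f_R|\qquad\text{for all children }R'\text{ of }R .$$
If $\Theta_R=0$, or if $\Theta_{R'}<c_0\Theta_R$ for some child, we put $\eta_R=2$ instead.

**Lemma 5.2.** *If $\sum_{R\ni w,\ l(R)\le1}\eta_R^2<\infty$ for $\lambda$-a.e. $w$, then $\lambda$ is not singular with respect to Lebesgue measure.*

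*Proof.* Let $\delta>0$. By the dyadic density theorem, there are a cube $R_0$ with $\lambda(R_0)>0$ and a set $\mathcal G\subset R_0$ such that $\lambda(R_0\setminus\mathcal G)\le\delta\lambda(R_0)$ and $\sum_{w\in R\subset R_0}\eta_R^2\le1$ for $w\in\mathcal G$.

Give $R_0$ normalized Lebesgue measure, and let $R_0\supset R_1\supset\cdots$ be the dyadic cubes containing a random point. Then $Z_k=\Theta_{R_k}/\Theta_{R_0}$ is a martingale. Let $T$ be the first $k$ with $\sum_{i\le k}\eta_{R_i}^2>1$.

For $k<T$, the numbers $\xi_k=Z_{k+1}/Z_k-1$ are martingale differences with $\xi_k\ge c_0-1$. By orthogonality of the differences $f_{R_{k+1}}-f_{R_k}$,
$$\mathbb E\sum_{k<T}\xi_k^2\le2+2C_0^2\|f\|_\infty^2 .$$
We have $\log(1+\xi_k)\ge\xi_k-C_{c_0}\xi_k^2$. So the inequalities of Doob and Chebyshev give $c_1>0$, independent of $\delta$, such that $\inf_{k\le T}Z_k\ge c_1$ with probability at least $\frac12$.

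The stopping cubes do not meet $\mathcal G$, so $\mathbb E[Z_T;\,T<\infty]\le\delta$. Take $\delta=c_1/4$. Then, with probability at least $\frac14$, we have $T=\infty$ and $Z_k\ge c_1$ for all $k$. If $\lambda$ were singular, $Z_k$ would tend to $0$ almost surely. ∎

### 5.2. The proof of Theorem 5.1

Suppose that the theorem fails. Then there is a compact set $F$ satisfying (4.1) with $\mu_1(F)>0$ and $\mathcal H^n(F)=0$. Apply Proposition 4.1, and put $D=\{V_0>0\}$ and $\rho_k=2^{-k}$.

For $x\in F$ and $r\le10$, (H4) and Lemma 2.3(c) give
$$\mu_1(B(x,r))\approx|p_{x,r}|\,r^n.\tag{5.1}$$
Lemma 2.3(a) gives $|p_{x,2r}|\le(1+C\varepsilon)|p_{x,r}|$. Hence, for $\varepsilon$ small,
$$\mu_1(B(x,tr))\lesssim t^{n+1/2}\mu_1(B(x,r))\qquad\text{for }t\ge1,\ tr\le10.\tag{5.2}$$

**Step 1: $D$ is close to $\Omega$.** For $k\ge1$ put $\beta_k(x)=\rho_k^{-n-1}|(D\triangle\Omega)\cap B(x,\rho_k)|$. We claim that
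$$\sum_k\beta_k(x)^2<\infty\qquad\text{for }\mu_1\text{-a.e. }x\in F.\tag{5.3}$$

Let $S_i$ be the part of $D\triangle\Omega$ where $\rho_i\le\operatorname{dist}(\cdot,F)<2\rho_i$. Let $\mathcal N_i$ be a maximal $\rho_i$-separated subset of $F$. For $z\in\mathcal N_i$ put
$$b_i(z)=\rho_i^{-n-1}|S_i\cap B(z,3\rho_i)| .$$
Compare both $D$ and $\Omega$ with the half-space $\{\ell_{x,10^4\rho_i}>0\}$. Proposition 4.1(c) and the definition of $e$ give
$$b_i(z)\lesssim e(x,10^4\rho_i)\qquad\text{for all }x\in F\text{ with }|x-z|\le2\rho_i .$$
Given any point $y$, we use this bound with $x\in F$ nearest to $y$. By (3.1) and (4.1), it shows that $\sum_i\sum_{z\in\mathcal N_i}b_i(z)^2\chi_{B(z,\rho_i)}(y)\lesssim1$. Hence
$$\sum_i\sum_{z\in\mathcal N_i}b_i(z)^2\,\mu_1(B(z,\rho_i))<\infty.\tag{5.4}$$

Since $F\subset\Gamma$, the set $\mathcal N_i\cap B(x,4\rho_k)$ has at most $C2^{(i-k)n}$ points when $i>k$. Also
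$$\beta_k(x)\le\sum_{i>k}2^{-(i-k)(n+1)}\sum_{z\in\mathcal N_i\cap B(x,4\rho_k)}b_i(z).$$
By the Cauchy–Schwarz inequality,
$$\beta_k(x)^2\lesssim\sum_{i>k}2^{-(i-k)(n+1)}\sum_{z\in\mathcal N_i\cap B(x,4\rho_k)}b_i(z)^2 .$$
Integrate over $F$ with respect to $\mu_1$ and sum in $k$. By (5.2), the result is at most a constant times (5.4). This proves (5.3).

**Step 2: the flux through $\Gamma$ is bounded.** For Lipschitz $\varphi$ with compact support in $B(0,5)$, define the vector
$$\mathcal F(\varphi)=-\int_D\mathcal A^T\nabla\varphi .$$
Let $\psi_\delta=\min(1,\delta^{-1}\operatorname{dist}(\cdot,D^c))$. The columns of $\mathcal A$ are divergence free, so $\int\mathcal A^T\nabla(\varphi\psi_\delta)=0$. By Proposition 4.1(a), $\partial D\cap B(0,10)\subset\Gamma$. Therefore
$$|\mathcal F(\varphi)|\lesssim\limsup_{\delta\to0}\frac1\delta\int_{\{\operatorname{dist}(\cdot,\Gamma)<\delta\}}|\varphi|\lesssim\int_{\mathbb D}|\varphi\circ\Psi| .$$
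So there is $f\in L^\infty(\mathbb R^n;\mathbb R^{n+1})$ such that $\mathcal F(\varphi)=\int_{\mathbb D}(\varphi\circ\Psi)\,f$.

**Step 3: comparison of $\mu_1|_F$ with the flux.** Let $x\in F$ and $p=p_{x,\rho_k}$. Let $\varphi$ be supported in $B(x,\rho_k)$ with $\operatorname{Lip}\varphi\le\rho_k^{-1}$. Then
$$\Big|\int\varphi\,d\mu_1-p\cdot\mathcal F(\varphi)\Big|=\Big|\int\mathcal A(\nabla u_1-p\chi_D)\cdot\nabla\varphi\Big|\lesssim\big(e(x,\rho_k)+\beta_k(x)\big)|p|\rho_k^n .$$

Let $\lambda$ be the image of $\mu_1|_F$ under $\Psi^{-1}$. It is a nonzero singular measure on $\mathbb R^n$. Apply Lemma 2.4 to the measure $\mu_1$ and the function $h=\chi_F$, and use (5.1) and (5.3). For $\mu_1$-a.e. $x\in F$ we obtain $h_k\to1$ and a square summable sequence $\eta_k$ such that, for all large $k$ and all $\varphi$ as above,
$$\Big|\int\varphi\circ\Psi\,d\lambda-h_k\,p\cdot\int_{\mathbb D}(\varphi\circ\Psi)\,f\Big|\le\eta_k|p|\rho_k^n.\tag{5.5}$$

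**Step 4: passage to dyadic cubes.** Estimate (5.5) requires Lipschitz test functions, so we double the number of variables. On $\mathbb R^n\times\mathbb R^n$, let $\tilde\lambda$ be the image of $d\lambda(y)\,dz$ under $(y,z)\mapsto(y+z,z)$. Put $\tilde f(w,z)=f(w-z)$. The measure $\tilde\lambda$ is nonzero and singular.

For a dyadic cube $R=Q_1\times Q_2$ of side $l$, the quantities of Section 5.1 for $\tilde\lambda$ and $\tilde f$ are
$$\Theta_R=\int\phi_R\,d\lambda,\qquad \tilde f_R=\int\phi_R\,f,\qquad \phi_R(y)=\frac{|Q_2\cap(Q_1-y)|}{l^{2n}} .$$
The function $\phi_R$ is a product of hat functions. It has height $l^{-n}$ and Lipschitz constant at most $Cl^{-n-1}$, and it is supported on a cube of side $2l$.

Let $x=\Psi(y)$ be a $\mu_1$-density point of $F$ at which (5.5) holds. Let $R\ni(y+z,z)$ have side $l=\rho_k/K'$, where $K'$ is a large dyadic dimensional constant and $k$ is large. Let $R'$ be either $R$ or one of its children. Then $\Psi$ maps $\operatorname{supp}\phi_{R'}$ into $B(x,\rho_k/2)$. So $\phi_{R'}\circ\Psi^{-1}$ extends to a function supported in $B(x,\rho_k)$ with Lipschitz constant at most $Cl^{-n-1}$. By (5.5),
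$$|\Theta_{R'}-h_k\,p\cdot\tilde f_{R'}|\lesssim\eta_k|p|.\tag{5.6}$$

We claim that $\Theta_{R'}\approx|p|$. The upper bound follows from (5.1). For the lower bound, let $y'$ be the center of $\operatorname{supp}\phi_{R'}$. By Proposition 4.1(b), the plane $\{\ell_{x,\rho_k}=0\}$ passes within $C\varepsilon\rho_k$ of $\Psi(y')$. So Lemma 2.3(c) gives
$$\mu_1(B(\Psi(y'),l/8))\gtrsim|p|\,l^n .$$
Since $x$ is a density point of $F$, (5.1) shows that the same bound holds for $\mu_1|_F$ when $k$ is large. Hence $\lambda(B(y',l/4))\gtrsim|p|\,l^n$. As $\phi_{R'}\gtrsim l^{-n}$ on this ball, the claim follows.

Combining the claim with (5.6), we find for every child $R'$ of $R$ that
$$\Theta_{R'}\ge c\,\Theta_R,\qquad \Big|\frac{\Theta_{R'}}{\Theta_R}-1\Big|\le C\eta_k+C|\tilde f_{R'}-\tilde f_R| .$$
Thus Lemma 5.2 applies to $\tilde\lambda$, and this contradicts its singularity. ∎

## 6. Applications to free boundary problems

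### 6.1. The proofs of Theorems 1.1 and 1.2

Theorem 1.1 follows at once from Theorem 3.1 and Proposition 4.1 in Case N.

For Theorem 1.2, assume first that the domains are bounded. Let $u_i$ be the Green function $G_{\Omega_i}(x_i,\cdot)$ of $L_A$, extended by zero. Then $u_i\ge0$, $u_1u_2=0$, and $u_i\in W^{1,2}_{\rm loc}$ away from $x_i$.

Let $\varphi\in C_c^\infty(\mathbb R^{n+1}\setminus\{x_i\})$. The Perron solution with datum $\varphi$ differs from $\varphi$ by an element of $W^{1,2}_0(\Omega_i)$, with no regularity assumption on $\partial\Omega_i$ [HKM93, Chapter 9]. Representing this element by the Green function gives
$$\int\varphi\,d\omega_i=-\int A^T\nabla u_i\cdot\nabla\varphi .$$

Let $\Phi$ be bi-Lipschitz harmonic coordinates in a ball $U$ that contains neither pole. On $\Phi(U)$ define
$$\mathcal A=\Big(\frac{D\Phi\,A^T\,D\Phi^T}{|\det D\Phi|}\Big)\circ\Phi^{-1}.$$
This matrix is bounded and uniformly elliptic, and
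$$\operatorname{div}\big(\mathcal A\nabla(u_i\circ\Phi^{-1})\big)=\Phi_\#\omega_i .$$
The coordinate functions are solutions for $\mathcal A$, so its columns are divergence free.

If $n\ge2$, we must check that $\mathcal A$ is locally in VMO. On a ball $B$ of radius $r$, compare $\Phi$ with the solution that has the same boundary values and the constant coefficients given by the average of $A^T$ over $B$. The energy estimate and interior estimates for constant coefficients show that, for $t<\frac12$, the mean oscillation of $D\Phi$ on $tB$ is at most
$$C\|D\Phi\|_\infty\Big(t+t^{-(n+1)/2}\,\mathtt w_A(r)^{1/2}\Big).$$
So $D\Phi$ is locally in VMO. The same then holds for $\mathcal A$, since VMO is preserved by Lipschitz functions of the values and by bi-Lipschitz changes of variables.

We are now in Case D. Apply Theorem 3.1, Proposition 4.1 and Theorem 5.1, and pull back by $\Phi$. We find that $(\omega_1\wedge\omega_2)|_U$ is carried by countably many bi-Lipschitz discs and is absolutely continuous with respect to $\mathcal H^n$. For unbounded domains, apply this to $\Omega_i\cap B(0,R)$. The corresponding elliptic measures, restricted to $B(0,R)$, increase to $\omega_i$ as $R\to\infty$, so the same conclusion holds.

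Cover $E$ by countably many balls $U$, and let $\Sigma$ be the union of all the discs. On $E$, the measures $\omega_1$, $\omega_2$ and $\omega_1\wedge\omega_2$ are mutually absolutely continuous. The measure $\mathcal H^n|_\Sigma$ is $\sigma$-finite. We take $F$ to be the subset of $E\cap\Sigma$ where the density of $\omega_1|_E$ with respect to $\mathcal H^n|_\Sigma$ is positive. ∎

### 6.2. The proof of Corollary 1.3

In case 3 we take $\Phi$ to be the identity. In cases 1 and 2, $A\in\mathrm{VMO}$, and we look for $\Phi_k=x_k+w_k$ in a small ball $B$ of radius $r$, with $w_k=0$ on $\partial B$. It suffices to show that $\sup_{\frac12B}|\nabla w_k|\to0$ as $r\to0$.

In case 1, $w_k$ solves $\operatorname{div}(A^T\nabla w_k)=-\operatorname{div}(A^Te_k)$. The energy estimate and the gradient estimate of Dong and Kim [DK17] give
$$\sup_{\frac12B}|\nabla w_k|\le C_A\Big(\mathtt w_A(r)^{1/2}+\int_0^r\mathtt w_A(t)\,\frac{dt}t\Big)\longrightarrow0 .$$

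In case 2, put $b_i=\sum_j\partial_jA_{ij}$. For $w_k\in W^{2,q}$, the equation becomes
$$\sum A_{ij}\partial_{ij}w_k=-b\cdot\nabla w_k-b_k .$$
The $W^{2,q}$ theory of [CFL93] and the contraction principle give a solution for small $r$. By Morrey's inequality,
$$\sup_B|\nabla w_k|\le C_{A,q}\,r^{1-(n+1)/q}\|b\|_{L^q(B)}\longrightarrow0 .\qquad∎$$

### 6.3. The hypothesis on harmonic coordinates cannot be dropped

The following example is assembled from classical facts; compare [JW26, Appendix A]. Define $f$ on the unit disc by
$$\log f'(z)=\varepsilon\sum_{k\ge1}k^{-1/2}z^{2^k},$$
with $\varepsilon>0$ small. Then $(1-|z|^2)|f''/f'|$ is small and tends to $0$ as $|z|\to1$. By Becker's theorem [Be72], $f$ extends to a quasiconformal map of the plane whose dilatation is smooth off the unit circle and tends to $0$ there. The matrix
$$A=\Big(\frac{Df\,Df^T}{\det Df}\Big)\circ f^{-1}$$
is therefore continuous and uniformly elliptic.

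Let $\Omega_1=f(\{|z|<1\})$ and $\Omega_2=f(\{1<|z|<2\})$. A function $v$ solves $L_Av=0$ exactly when $v\circ f$ is harmonic. So on $\partial\Omega_1$ both elliptic measures are equivalent to the image of arc length under $f$, and $\omega_1$ is the harmonic measure of $\Omega_1$.

The series above is lacunary and its coefficients are not square summable. Hence $f'$ has a finite nonzero angular limit almost nowhere. By the theorems of McMillan and Makarov [GM05, Chapter VI], $\omega_1$ is singular with respect to $\mathcal H^1$. By [BJ90], it then vanishes on every rectifiable curve. So the conclusion of Theorem 1.2 fails for this continuous matrix.
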